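\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\home}{home}
\DeclareMathOperator{\away}{away}
\DeclareMathOperator{\tagof}{tag}
\DeclareMathOperator{\cut}{cut}
\newcommand{\kin}{\mathsf{in}}
\newcommand{\kout}{\mathsf{out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Deterministic Competitive Ratio of Sorting with\\
Priced Information: Almost Linear, but Not Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
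In \emph{sorting with priced information}, posed by (Charikar, Fagin,
Guruswami, Kleinberg, Raghavan and Sahai, STOC 2000), each pair of $n$ keys has
a known comparison cost. An algorithm is measured against the cheapest proof of
the sorted order, which compares the consecutive keys. For arbitrary costs, a
competitive ratio of $O(n)$ has been known since 2001, and a matching lower
bound has often been assumed. (Goswami and Jacob, APPROX 2024) pointed out that
this lower bound was proved only for finding the maximum. They asked whether
sorting has an $\Omega(n)$ lower bound or an $o(n)$-competitive algorithm.

We answer this question and determine the exponent of the deterministic problem.
The optimal deterministic competitive ratio $\rho(n)$ satisfies
\[
 n/2^{O(\sqrt{\log n})}\;\le\;\rho(n)\;=\;o(n).
\]

As our main result, we show that every deterministic algorithm has ratio
$n^{1-o(1)}$, and ratio $n^{1-1/W-o(1)}$ already with $W$ distinct finite costs.
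The proof builds a Hamiltonian analogue of dense Ruzsa--Szemer\'edi graphs:
$m^{1-o(1)}$ orders of $m$ elements such that, whenever two elements are
consecutive in one order, all the other orders agree on which comes first.

As our second result, we use the regularity lemma to give a deterministic
algorithm with ratio $o(n)$ for arbitrary costs. Thus the assumed linear lower
bound is false, but for deterministic algorithms it is false only by a factor
$n^{o(1)}$.
\end{abstract}

\section{Introduction}

Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai \cite{CFGKRS}
initiated the competitive analysis of queries that carry prices. One of the
problems they left open is sorting. There are $n$ keys, and comparing keys $u$
and $v$ has a known cost $c(u,v)\in[0,\infty]$. If the sorted order is
$x_1\prec\dots\prec x_n$, then every proof of this order compares $x_i$ with
$x_{i+1}$ for all $i$, and these comparisons suffice. The cheapest proof
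therefore costs $\OPT=\sum_i c(x_i,x_{i+1})$. An algorithm is
\emph{$\rho$-competitive} if it never pays more than $\rho\cdot\OPT$.

\vspace{1mm}\noindent\textit{\underline{Special cost functions}.}
Polylogarithmic ratios are known for several kinds of structured costs
\cite{GK01}, for metric costs \cite{GK05}, and for random costs \cite{AKM}. The
case of costs in $\{1,\infty\}$ is called \emph{generalized sorting}. Huang,
Kannan and Khanna \cite{HKK} solved it with $\widetilde O(n^{3/2})$ comparisons,
and Kuszmaul and Narayanan \cite{KN} improved this for sparse graphs. In 2026
the bound fell to $\widetilde O(n^{4/3})$ (Behnezhad and Ferrante \cite{BF}), to
$O(n\log^4 n)$ (Khanna, Putterman and Song \cite{KPS}), and to the optimal
$O(n\log n)$ (Daliri and Mackey \cite{DM}). These algorithms for generalized
sorting are all randomized.

\vspace{1mm}\noindent\textit{\underline{Arbitrary costs}.}
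Much less is known in general. Gupta and Kumar \cite{GK01} obtained the ratio
$O(n)$; see also the account in \cite{JWZZ}. They also gave an instance on which
\emph{finding the maximum} has ratio $\Omega(n)$, and this bound has since been
quoted as a bound for sorting, for example in \cite{KN}. Goswami and Jacob
\cite{GJ} observed that it does not transfer, since a proof of the whole order
can cost far more than a proof of the maximum. For the costs $\{0,1,n,\infty\}$
used in that instance they gave a randomized
$\widetilde O(n^{3/4})$-competitive sorting algorithm. Jiang, Wang, Zhang and
Zhang \cite{JWZZ} then achieved the randomized ratio
$\widetilde O(n^{1-1/(2W)})$ when there are $W$ distinct costs, which gives no
improvement over $O(n)$ once $W$ reaches $\log n$.

For arbitrary costs, the best published bounds that we know of are thus the
$\Omega(\log n)$ of unit-cost sorting and the $O(n)$ of Gupta and Kumar. This
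leaves the following question, raised in \cite{GJ}.

\begin{center}
\textit{Does sorting with arbitrary costs force a linear competitive ratio,\\
or can some algorithm achieve $o(n)$?}
\end{center}

\section{Our Results and Technical Overview}

Let $\rho(n)$ be the best ratio that deterministic algorithms can guarantee on
$n$ keys with arbitrary costs. We show that a sublinear ratio is possible, and
that a polynomial saving is not.

\begin{theorem}[Deterministic Competitive Ratio]\label{thm:main}
$n/2^{O(\sqrt{\log n})}\le\rho(n)$ and $\rho(n)=o(n)$.
\end{theorem}

These bounds have the shape of the classical bounds of Ruzsa and Szemer\'edi
\cite{RS}, and they come from the same two sources. The lower bound uses
Behrend's sphere \cite{Behrend}, and the upper bound uses Szemer\'edi's
regularity lemma \cite{Szemeredi}.

\subsection{An Almost Linear Lower Bound}

\begin{theorem}[Lower Bound]\label{thm:lower}
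There is an absolute constant $a$ such that the following holds for all
sufficiently large $n$ and all integers $1\le W\le\log n$. There is a cost
function on $n$ keys, whose finite values are at most $W$ distinct positive
integers, on which every deterministic sorting algorithm has competitive ratio
at least
\[
 n^{1-1/W}\cdot 2^{-a\sqrt{\log n}}.
\]
\end{theorem}

Taking $W=\lfloor\log n\rfloor$ gives the lower bound of
Theorem~\ref{thm:main}. Already two finite costs force the ratio
$n^{1/2-o(1)}$. In general, no deterministic algorithm can beat the form
$n^{1-\Theta(1/W)}$ that \cite{JWZZ} achieve with randomization. Infinite costs
are not essential (Remark~\ref{rem:finite}).

\subsubsection{Unanimous Families}

We call a family of total orders \emph{unanimous} if, whenever two elements are
consecutive in one of the orders, all the \emph{other} orders rank these two in
the same way. A consecutive pair is then of one of two kinds. Either every order
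has it in the same direction, or this one order has it in a direction of its
own. In the second case we call the pair \emph{private} to that order.

\begin{theorem}[Large Unanimous Families]\label{thm:family}
There is a constant $b$ such that for every integer $D\ge4$ there is a unanimous
family of at least $2^{D^2-3D}$ orders on a set of at most $2^{D^2+bD}$
elements.
\end{theorem}

Given such a family of $t$ orders, an adversary allows only the comparisons
between pairs that are consecutive in some order, and always gives the answer of
the other orders. Each comparison then harms at most one of the $t$ orders. This
is not yet a lower bound, because a single cheap comparison rules that order out.
We therefore replace each private pair by a \emph{ladder} of comparisons with
geometrically increasing prices. When the algorithm buys the cheap rungs, the
order survives by a local change that uses the next rung. With $\log n$ rungs,
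this raises its $\OPT$ by only a constant times the money spent. After the
algorithm has spent $\Theta(tn)$ in total, two orders have received only $O(n)$
each. Both are still possible, and both have $\OPT=O(n)$.

\subsubsection{Constructing the Family}

The starting point is familiar from Behrend-type constructions of
Ruzsa--Szemer\'edi graphs \cite{Behrend,RS,AMS}. Orders are indexed by integer
vectors $\theta$ on a sphere, and they sort a set of grid points $x$, our
\emph{posts}, essentially by $\ip{\theta}{x}$. In order $\theta$ we join the post
$x$ to the next post by a \emph{connector} labelled $x-10\theta$. Many orders
share this connector. By strict convexity of the sphere, every other order that
uses it puts it strictly after both posts.

The main difficulty is that sorting needs a \emph{Hamiltonian} path. Each order
uses only some of the connectors, and it must also pass through all the unused
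ones. Joining those by a second set of connectors only moves the problem, and
makes the set larger. Three ideas close the loop.
\begin{itemize}
\item Connectors are grouped into \emph{lanes} that are used completely or not
at all. An unused lane is stored in one piece at a single post, so there are few
pieces to join.
\item There are four zones of posts. Each zone stores the lanes of another, in a
cyclic pattern chosen so that a stored lane is always on the correct side of the
units it is compared with.
\item In two of the zones, the pattern fails if two neighboring lanes are in use
together. A short \emph{tag} on each lane prevents this. It records one
coordinate of $\theta$, which is enough to certify that the neighbor is unused.
\end{itemize}

\subsection{A Sublinear Algorithm for Arbitrary Costs}

\begin{theorem}[Upper Bound]\label{thm:upper}
For every $\varepsilon>0$ there are an integer $n_0$ and a deterministic
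polynomial-time algorithm that is $\varepsilon n$-competitive for every cost
function on $n\ge n_0$ keys.
\end{theorem}

All but $\delta n$ edges of the cheapest proof cost at most $\OPT/(\delta n)$.
We show that comparing a suitable set of $\delta^2n^2$ such cheap pairs, chosen
in advance, always arranges the keys into $O(\delta n)$ sorted chains. This step
is an ordered version of the matching covers that Assadi, Behnezhad, Khanna and
Li \cite{ABKL} obtain from the regularity lemma. We then merge the chains by
searching for predecessors, as in \cite{GJ,JWZZ}. The saving is too small to
absorb a factor $\log n$, so we need a version of this search that loses only
$\log(1/\delta)$.

\vspace{2mm}\noindent\textbf{What is not claimed.} Theorem~\ref{thm:upper} rules
out an $\Omega(n)$ lower bound for all algorithms, but Theorem~\ref{thm:lower}
concerns deterministic algorithms only. The threshold $n_0$ is of tower type in
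$1/\varepsilon$, and we do not determine $\rho(n)$ within the remaining factor
$2^{O(\sqrt{\log n})}$.

\vspace{2mm}\noindent\textbf{Organization:} Section~\ref{sec:defs} gives the
definitions. Section~\ref{sec:lower} proves Theorems~\ref{thm:family}
and~\ref{thm:lower}, and Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}.

\section{Problem Definitions}\label{sec:defs}

Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$.

\begin{definition}[Sorting with Priced Information \cite{CFGKRS}]
Input: A set $V$ of $n$ keys and a cost $c(u,v)\in[0,\infty]$ for each unordered
pair. A total order $x_1\prec\dots\prec x_n$ of $V$ is hidden. Comparing $u$ and
$v$ costs $c(u,v)$ and reveals which is smaller.

\noindent Promise: $\OPT=\sum_{i=1}^{n-1}c(x_i,x_{i+1})$ is finite.

\noindent Output: The order $\prec$.
\end{definition}

An algorithm is \emph{$\rho$-competitive} on $c$ if, for every order satisfying
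the promise, it is correct and pays at most $\rho\cdot\OPT$. We let $\rho(n)$ be
the infimum of all $\rho$ such that every cost function on $n$ keys has a
deterministic $\rho$-competitive algorithm. In particular, the lower bound holds
for algorithms tailored to $c$, with unlimited computation. For running times we
assume that finite costs are rationals written in binary.

\begin{definition}[Unanimous Family]\label{def:unanimous}
Let $(\pi_\theta)_{\theta\in\Theta}$ be $t\ge2$ distinct total orders on a set of
$m$ \emph{units}. An ordered pair $(u,v)$ is a \emph{step} of $\pi_\theta$ if $v$
immediately follows $u$ in $\pi_\theta$. Such a step is
\begin{itemize}
\item \emph{fixed} if $u$ precedes $v$ in $\pi_{\theta'}$ for every
$\theta'\ne\theta$;
\item \emph{private to $\theta$} if $v$ precedes $u$ in $\pi_{\theta'}$ for every
$\theta'\ne\theta$.
\end{itemize}
The family is \emph{unanimous} if every step of every order is fixed or private.
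\end{definition}

No ordered pair is both fixed and private, and a private pair is a step of
exactly one order.

\section{Results on the Lower Bound}\label{sec:lower}

Section~\ref{sec:ladder} turns a unanimous family into a hard cost function.
Sections~\ref{sec:construct} and~\ref{sec:verify} construct a large family, and
Section~\ref{sec:together} combines the two.

\subsection{From Unanimous Families to Hard Costs}\label{sec:ladder}

\begin{lemma}[Price ladder]\label{lem:ladder}
Suppose there is a unanimous family of $t\ge2$ orders on $m$ units. Let
$W\ge1$ and $n\ge2Wm$ be integers, and let $A=\lceil n^{1/W}\rceil$. Then there
is a cost function on $n$ keys, with values in $\{1,A,\dots,A^{W-1},\infty\}$,
on which every deterministic algorithm has competitive ratio at least $t/(10A)$.
\end{lemma}

\begin{proof}
\textbf{The costs.} Replace each unit $u$ by the sequence of $2W$ keys
\[
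 \kin_1(u),\dots,\kin_W(u),\ \kout_W(u),\dots,\kout_1(u).
\]
Add a sequence $z_1,\dots,z_r$ of $r=n-2Wm$ padding keys. The following pairs
have finite cost, and we give each a \emph{default answer}.
\begin{enumerate}
\item[(i)] Two consecutive keys in one of these sequences cost $1$, and by
default the earlier one is smaller. If $r\ge1$, then for every unit $u$ the pair
$\kout_1(u),z_1$ costs $1$, with default $\kout_1(u)\prec z_1$.
\item[(ii)] For each fixed step $(u,v)$, the pair $\kout_1(u),\kin_1(v)$ costs
$1$, with default $\kout_1(u)\prec\kin_1(v)$.
\item[(iii)] For each private step $(u,v)$ and all $i,j\in[W]$, the pair
$\kout_i(u),\kin_j(v)$ costs $A^{\max(i,j)-1}$, with default
$\kin_j(v)\prec\kout_i(u)$. These pairs form the \emph{ladder} of $(u,v)$.
\end{enumerate}
All other pairs cost $\infty$. No pair of keys is listed twice.

\smallskip\noindent\textbf{The adversary.} Let $B=tn/(4A)$. Run the algorithm
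with the default answers, until it halts or is about to make a comparison that
would take its total cost above $B$. Let $Q$ be the set of pairs compared so far.
Let $s_\theta$ be the total cost of the pairs of $Q$ in ladders of steps private
to $\theta$. Each ladder belongs to a single $\theta$, so
$\sum_\theta s_\theta\le B$. Hence more than $t/2$ indices, and so at least two,
satisfy
\begin{equation}\label{eq:light}
 s_\theta\le \frac{2B}{t}=\frac{n}{2A}<A^{W-1}.
\end{equation}
For each such $\theta$ we build an order $\prec_\theta$ of the keys that agrees
with all answers given and has $\OPT\le\frac52n$.

\smallskip\noindent\textbf{The surviving orders.} The \emph{depth} of a step
$(u,v)$ private to $\theta$ is the largest $\max(i,j)$ over the pairs
$\kout_i(u),\kin_j(v)$ in $Q$. It is $0$ if there is no such pair. By
\eqref{eq:light}, every depth is at most $W-1$.

Concatenate the sequences of the units in the order $\pi_\theta$, and append the
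padding. For each step $(u,v)$ private to $\theta$ with depth $d\ge1$, exchange
the last $d$ keys of $u$ with the first $d$ keys of $v$. This part of the order
becomes
\begin{equation}\label{eq:swap}
 \dots,\kout_{d+1}(u),\ \ \kin_1(v),\dots,\kin_d(v),\ \
 \kout_d(u),\dots,\kout_1(u),\ \ \kin_{d+1}(v),\dots
\end{equation}
Different exchanges move disjoint sets of keys. Let $\prec_\theta$ be the result.
The keys $\kin_W(u)$ are never moved, so $\prec_\theta$ determines $\pi_\theta$,
and different indices give different orders.

The exchanges reverse only pairs in ladders of steps private to $\theta$. So
$\prec_\theta$ gives the default answer on all pairs of type (i). It does so on
all pairs of type (ii), since $u$ precedes $v$ in $\pi_\theta$ for a fixed step
$(u,v)$. It does so on the whole ladder of a step $(u,v)$ private to
$\theta'\ne\theta$, since then $v$ precedes $u$ in $\pi_\theta$. Finally, in the
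ladder of a step private to $\theta$, every pair of $Q$ has both indices at most
the depth, and \eqref{eq:swap} gives it the default answer. Thus $\prec_\theta$
agrees with all answers given.

All consecutive pairs of $\prec_\theta$ cost $1$, except for the three new pairs
in each exchange \eqref{eq:swap}. These cost $A^d$, $A^{d-1}$ and $A^d$. Their
sum is at most $3A\cdot A^{d-1}$, and $Q$ contains a pair of cost $A^{d-1}$ in
this ladder. Therefore $\prec_\theta$ has
\[
 \OPT\le n+3As_\theta\le\tfrac52n .
\]

\smallskip\noindent\textbf{Conclusion.} Two different orders satisfy the promise
and agree with all answers, so a correct algorithm cannot have halted. On either
order it therefore pays more than $B$, and its ratio exceeds
$B/(\frac52n)=t/(10A)$.
\end{proof}

\begin{remark}\label{rem:finite}
The proof uses the value $\infty$ only to know that such pairs are not in $Q$.
Any finite cost larger than $B$ serves equally well, so the lower bound also
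holds when every comparison is allowed.
\end{remark}

\subsection{Construction of a Large Unanimous Family}\label{sec:construct}

Fix $D\ge4$ and put
\[
 q=2^D,\qquad N=10q,\qquad C=3^D\cdot2NDq .
\]
The squared Euclidean norm takes at most $Dq^2$ values on $[q]^D$. Let
$\Theta\subseteq[q]^D$ be a largest set of vectors with the same norm. Then
\begin{equation}\label{eq:sphere}
 |\Theta|\ge\frac{q^D}{Dq^2}\ge2^{D^2-3D},
 \qquad\text{and}\qquad
 \ip{\theta'}{\theta'-\theta}=\tfrac12\|\theta'-\theta\|^2
 \quad\text{for all }\theta,\theta'\in\Theta .
\end{equation}

\subsubsection{Zones and Posts}

Every order $\pi_\theta$ consists of four \emph{zones}, in the sequence
$1,2,3,4$. Zones $1$ and $4$ are \emph{outer}, and zones $2$ and $3$ are
\emph{inner}. There are two kinds of units. A \emph{post} lies in the same zone
in every order. The other units are grouped into \emph{lanes}. Each lane
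\emph{serves} one zone and is \emph{stored} in another. The lanes that serve zone
$Z$ are stored in zone $\home(Z)$, and the lanes stored in zone $Z$ serve zone
$\away(Z)$. The parameters are as follows.

\begin{center}
\begin{tabular}{l|cccc}
zone $Z$ & $1$ & $2$ & $3$ & $4$\\ \hline
$\home(Z)$ & $3$ & $1$ & $4$ & $2$\\
$\away(Z)$ & $2$ & $4$ & $1$ & $3$\\
sign $\sigma_Z$ & $+1$ & $-1$ & $+1$ & $-1$\\
side length $L_Z$ & $2N$ & $N$ & $N$ & $2N$
\end{tabular}
\end{center}

When a zone $Z$ is under discussion, \emph{beyond} means ``later than'' if
$\sigma_Z=+1$ and ``earlier than'' if $\sigma_Z=-1$. The table shows two facts.
\begin{enumerate}
\item[(Z1)] Zone $\home(Z)$ is beyond both zone $Z$ and zone $\away(Z)$.
\item[(Z2)] If $Z$ is inner, then zone $Z$ is beyond zone $\away(Z)$.
\end{enumerate}

The \emph{columns} of zone $Z$ are the points of $X_Z=\{0,\dots,L_Z-1\}^D$. Let
$x^*=(L_Z-1,\dots,L_Z-1)$. Zone $Z$ has an \emph{ordinary post} $(x,j)$ for each
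$x\in X_Z$ and $j\in[C]$, and one \emph{final post} $(x^*,C+1)$. Different zones
have different posts. The \emph{height} of a post under $\theta$ is
\[
 h_\theta(x,j)=\ip{\theta}{x}+j .
\]
We want to list the posts by height while moving only slowly between columns. We
use a classical theorem.

\begin{fact}[Sekanina \cite{Sekanina}, Karaganis \cite{Karaganis}]\label{fact:cube}
For any two distinct vertices $u,v$ of a finite connected graph, the vertices can
be listed, each exactly once, starting at $u$ and ending at $v$, so that
consecutive vertices are at distance at most $3$.
\end{fact}

\begin{lemma}[Listing the posts]\label{lem:posts}
For every zone and every $\theta\in\Theta$, the posts of the zone can be listed,
ending with the final post, so that any post $p=(x,j)$ and its successor
$p^+=(x^+,j^+)$ satisfy
\[
 0\le h_\theta(p^+)-h_\theta(p)\le1
 \qquad\text{and}\qquad \|x^+-x\|\le3 .
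\]
\end{lemma}

\begin{proof}
Let $R=\ip{\theta}{x^*}$, so that $1\le R<C$. The ordinary posts have heights
$1,\dots,R+C$. Those of height $\ell$ correspond one-to-one to the columns in
\[
 S_\ell=\{x\in X_Z:\ \ell-C\le\ip{\theta}{x}\le\ell-1\}.
\]
All coordinates of $\theta$ are positive. For $\ell\le C$ the lower constraint is
vacuous, so $S_\ell$ contains $0$ and is closed under decreasing a coordinate
within $X_Z$. For $\ell\ge C$ the upper constraint is vacuous, so $S_\ell$
contains $x^*$ and is closed under increasing a coordinate within $X_Z$. In
particular $S_C=X_Z$, and every $S_\ell$ induces a connected subgraph of the grid.

Apply Fact~\ref{fact:cube} to each $S_\ell$ with at least two points. For
$\ell<C$, go from $0$ to a grid neighbor of $0$. For $\ell=C$, go from $0$ to
$x^*$. For $\ell>C$, go from $x^*$ to a grid neighbor of $x^*$. Concatenate the
lists by increasing $\ell$, and append the final post, which has column $x^*$ and
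height $R+C+1$. Grid distance is at least Euclidean distance, so both conditions
hold.
\end{proof}

\subsubsection{Lanes}

A lane $\lambda$ is a sequence of $2C$ units $\lambda_1,\dots,\lambda_{2C}$. For
each zone $Z$, column $x\in X_Z$ and index $\theta$, we will name a lane
$\lambda_Z(x,\theta)$ that serves $Z$. Equal names in the same zone denote the
same lane, and the lanes serving $Z$ are exactly those that get named. A lane
serving $Z$ is \emph{active at $\theta$} if it equals $\lambda_Z(x,\theta)$ for
some $x$, and \emph{idle at $\theta$} otherwise. Each lane is stored at an
ordinary post, and each post stores at most one lane.

\smallskip\noindent\textbf{Lanes serving an inner zone.} For inner $Z$, the name
of $\lambda_Z(x,\theta)$ is the vector
\[
 x-10\sigma_Z\theta .
\]
Each coordinate of this vector takes at most $N+10q=2N$ values, so there are at
most $(2N)^D$ such lanes. This is the number of columns of the outer zone
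$\home(Z)$. We store the lanes there arbitrarily, \emph{at most one per column}.
The lane named $y$ is active at $\theta$ if and only if
\begin{equation}\label{eq:active}
 0\le y_i+10\sigma_Z\theta_i\le N-1\qquad\text{for all } i\in[D].
\end{equation}

\smallskip\noindent\textbf{Lanes serving an outer zone.} Let $Z$ be outer, and
let $x\in X_Z$. If column $x$ stores no lane, or stores a lane that is active at
$\theta$, put $\tagof_Z(x,\theta)=\star$. Otherwise it stores a lane $\mu$ that
is idle at $\theta$. This lane serves the inner zone $\away(Z)$, so it violates
\eqref{eq:active} for that zone in some coordinate. Let $i$ be the first such
coordinate, and put $\tagof_Z(x,\theta)=(i,\theta_i)$. Since the violation
depends only on $\theta_i$, we have in this case:
\begin{enumerate}
\item[(T)] The lane $\mu$ is idle at every $\theta'$ with $\theta'_i=\theta_i$.
\end{enumerate}
The name of $\lambda_Z(x,\theta)$ is the pair
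\[
 \bigl(x-10\sigma_Z\theta,\ \tagof_Z(x,\theta)\bigr).
\]
There are at most $(3N)^D(Dq+1)\le N^DC$ such lanes. The inner zone $\home(Z)$
has $N^DC$ ordinary posts, and we store the lanes at distinct ones arbitrarily.

The definitions are not circular. Tags depend only on the lanes serving inner
zones, which were named and stored first.

\subsubsection{The Orders}

Fix $\theta$. For an ordinary post $p=(x,j)$ of zone $Z$, let
$\lambda=\lambda_Z(x,\theta)$. The \emph{block} of $p$ is the sequence
\begin{equation}\label{eq:block}
 p,\quad \lambda_{2j-1},\quad [\,\mu_1,\dots,\mu_{2C}\,],\quad \lambda_{2j},
\end{equation}
where the bracketed part is present exactly when $p$ stores a lane $\mu$ that is
idle at $\theta$. The block of a final post is that post alone. Zone $Z$ of
$\pi_\theta$ is the concatenation of the blocks of its posts, in the order given
by Lemma~\ref{lem:posts}.

Every unit appears exactly once. This is clear for posts and for the units of
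idle lanes. The name of an active lane, together with $\theta$, determines the
unique column $x$ with $\lambda_Z(x,\theta)$ equal to that lane. Its units appear
in the blocks of $(x,1),\dots,(x,C)$. So $\pi_\theta$ is a total order on a set
of units that does not depend on $\theta$.

\subsection{Proof of Theorem~\ref{thm:family}}\label{sec:verify}

The next lemma is the heart of the construction.

\begin{lemma}[Neighbors of an active lane]\label{lem:beyond}
Let $\lambda$ serve zone $Z$ and be active at $\theta$. Let $g$ be a unit of
$\lambda$, and let $u\notin\lambda$ be immediately before or after $g$ in
$\pi_\theta$. Then $g$ is beyond $u$ in $\pi_{\theta'}$ for every
$\theta'\ne\theta$.
\end{lemma}

\begin{proof}
Let $g$ lie in the block of $p=(x,j)$ in $\pi_\theta$, so that
$\lambda=\lambda_Z(x,\theta)$. Let $p^+=(x^+,j^+)$ be the post that follows $p$
in the list for $\theta$. By \eqref{eq:block}, the unit $u$ is $p$, or $p^+$, or
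a unit of a lane $\mu$ that is stored at $p$ and idle at $\theta$. So in
$\pi_{\theta'}$, the unit $u$ lies in the block of $p$ or of $p^+$, unless
$u\in\mu$ and $\mu$ is active at $\theta'$. In that event it lies in zone
$\away(Z)$. There are three cases.

\smallskip\noindent\emph{Case 1: $\lambda$ is idle at $\theta'$.} Then $g$ lies
in zone $\home(Z)$, and $u$ lies in zone $Z$ or zone $\away(Z)$. The claim
follows from (Z1).

\smallskip\noindent\emph{Case 2: $\lambda$ is active at $\theta'$, and $u$ lies
in zone $\away(Z)$.} Then $g$ lies in zone $Z$. If $Z$ is inner, the claim
follows from (Z2). We show that $Z$ cannot be outer. If it were, then $\mu$ would
be the unique lane stored in column $x$. As $\mu$ is idle at $\theta$, the tag in
the name of $\lambda$ would be a pair $(i,\theta_i)$ for which (T) holds. Since
$\lambda$ is active at $\theta'$, this pair also equals $\tagof_Z(x',\theta')$
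for some column $x'$. The definition of tags then gives $\theta'_i=\theta_i$. By
(T), $\mu$ is idle at $\theta'$, contrary to the assumption of this case.

\smallskip\noindent\emph{Case 3: $\lambda$ is active at $\theta'$, and $u$ lies
in the block of $p$ or of $p^+$.} Write $\lambda=\lambda_Z(x',\theta')$. In
$\pi_{\theta'}$ the unit $g$ lies in the block of $p'=(x',j)$. Comparing the two
names of $\lambda$ gives $x'-x=10\sigma_Z(\theta'-\theta)$. Let
$d=\|\theta'-\theta\|\ge1$. By \eqref{eq:sphere},
\[
 \sigma_Z\bigl(h_{\theta'}(p')-h_{\theta'}(p)\bigr)
 =10\ip{\theta'}{\theta'-\theta}=5d^2 .
\]
By Lemma~\ref{lem:posts} and the Cauchy--Schwarz inequality,
\[
 \bigl|h_{\theta'}(p^+)-h_{\theta'}(p)\bigr|
 =\bigl|h_\theta(p^+)-h_\theta(p)+\ip{\theta'-\theta}{x^+-x}\bigr|
 \le1+3d<5d^2 .
\]
So $h_{\theta'}(p')$ is strictly larger than both $h_{\theta'}(p)$ and
$h_{\theta'}(p^+)$ if $\sigma_Z=+1$, and strictly smaller than both if
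$\sigma_Z=-1$. Blocks appear in order of nondecreasing height. Hence the block of
$p'$ is beyond the blocks of $p$ and $p^+$, and $g$ is beyond $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By \eqref{eq:block}, each step of $\pi_\theta$ is of one of three kinds.
\begin{enumerate}
\item It joins two units of the same lane. The units of a lane appear by
increasing index in every order. For an active lane this holds because
$h_{\theta'}(x,j)$ increases strictly with $j$. So the step is fixed.
\item It joins the final post of a zone to the first post of the next zone. Posts
never change zones, so the step is fixed.
\item It joins a unit of an active lane to a unit outside that lane. By
Lemma~\ref{lem:beyond}, all the other orders rank these two units in the same
way. So the step is fixed or private.
\end{enumerate}
The orders are distinct. Indeed, $\pi_\theta$ begins with the post $(0,1)$ of
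zone $1$, followed by a unit of a lane whose name contains the vector
$-10\theta$. So the family is unanimous, and by \eqref{eq:sphere} it has at least
$2^{D^2-3D}$ members. Counting posts and lane units, the number of units is at
most
\[
 4\bigl((2N)^DC+1\bigr)+4\,(3N)^D(Dq+1)\cdot2C\;=\;2^{D^2+O(D)},
\]
because $N^D=10^D\,2^{D^2}$ and $C=2^{O(D)}$.
\end{proof}

\subsection{Putting everything together: Proof of Theorem~\ref{thm:lower}}
\label{sec:together}

Let $b$ be the constant of Theorem~\ref{thm:family}, and let $D$ be the largest
integer with $2W\cdot2^{D^2+bD}\le n$. Since $W\le\log n$ and $n$ is large, we
have $4\le D\le\sqrt{\log n}$. The maximality of $D$ gives
$2^{D^2}\ge n/(W\cdot2^{O(D)})$. So Theorem~\ref{thm:family} provides a unanimous
family on $m\le n/(2W)$ units with
\[
 t\ge2^{D^2-3D}\ge n/2^{O(\sqrt{\log n})}
\]
orders. Lemma~\ref{lem:ladder} now gives a cost function with at most $W$ finite
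values on which the ratio is at least $t/(10A)$, where $A\le2n^{1/W}$. This is
the claimed bound. For $W=\lfloor\log n\rfloor$ we have $n^{1/W}\le4$, which
proves the lower bound in Theorem~\ref{thm:main}.\qed

\section{Result on the Upper Bound: A linear ratio is never needed}
\label{sec:upper}

A \emph{chain} is a set of keys whose relative order is known, directly or by
transitivity, from the comparisons made so far.

\subsection{Algorithm details}

The algorithm has a parameter $0<\delta\le1/6$. It uses two subroutines, which we
describe next.

\begin{algorithm}[H]
\caption{Sorting with arbitrary costs}\label{alg:main}
\begin{algorithmic}
\STATE Compare all pairs of cost $0$. If this determines the order, stop.
\STATE Let $c_{\min}$ be the least positive cost.
\FOR{$K=c_{\min},\,2c_{\min},\,4c_{\min},\dots$}
  \STATE Let $G_K$ be the graph of all pairs of cost at most $K/(\delta n)$.
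  \STATE Apply Lemma~\ref{lem:sparse} to $G_K$ with $\eta=\delta^2$, obtaining a
  subgraph $H$.
  \STATE Compare all edges of $H$, and direct each from its smaller to its larger
  key.
  \STATE Partition $V$ into the minimum number $w$ of directed paths of $H$.
  \IF{$w\le3\delta n$}
    \STATE Merge these $w$ chains using Lemma~\ref{lem:merge}, and stop.
  \ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsubsection{A Sparse Subgraph That Works for Every Order}

For disjoint vertex sets $P,P'$, let $e(P,P')$ count the edges between them, and
call $e(P,P')/(|P||P'|)$ their density. The pair is \emph{$\gamma$-regular} if
all subsets of $P$ and $P'$ of sizes at least $\gamma|P|$ and $\gamma|P'|$ have
density within $\gamma$ of this value. We use two published results.

\begin{fact}[Szemer\'edi \cite{Szemeredi}; Alon, Duke, Lefmann, R\"odl and
Yuster \cite{ADLRY}]\label{fact:reg}
For every $\gamma>0$ there is an $M$ such that every graph on $n>M$ vertices has
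a partition $V_0,V_1,\dots,V_k$ with $1/\gamma\le k\le M$, $|V_0|\le\gamma n$ and
$|V_1|=\dots=|V_k|$, and a list of at most $\gamma k^2$ pairs, such that every
unlisted pair $(V_i,V_j)$ with $1\le i<j\le k$ is $\gamma$-regular. For fixed
$\gamma$, the partition and the list can be found in deterministic polynomial
time.
\end{fact}

\begin{fact}[Batson, Spielman and Srivastava \cite{BSS}]\label{fact:bss}
For every $0<\xi<1$, every graph on $n$ vertices has a subgraph with
$O(n/\xi^2)$ edges, carrying positive weights, in which the weight of each cut is
within a factor $1\pm\xi$ of the size of that cut in the graph. It can be found
in deterministic polynomial time.
\end{fact}

Given a total order on the vertices of a graph, an \emph{arc} is a pair $(u,v)$
such that $\{u,v\}$ is an edge and $u\prec v$. It goes \emph{from $S$ to $T$} if
$u\in S$ and $v\in T$. Arcs are \emph{independent} if they have distinct tails
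and distinct heads.

\begin{lemma}[Ordered matching cover]\label{lem:sparse}
Fix $0<\eta<1$. Given a graph $G$ on a sufficiently large number $n$ of vertices,
one can find in deterministic polynomial time a subgraph $H$ with at most
$\eta n^2$ edges and the following property. For every total order on the
vertices and all vertex sets $S,T$, if $H$ has no arc from $S$ to $T$, then $G$
has at most $\eta n$ independent arcs from $S$ to $T$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:reg} with $\gamma=\eta/5$, and let $s=|V_1|\ge n/(2M)$. Call
a pair of parts $(V_i,V_j)$ with $i,j\ge1$ and $i\ne j$ \emph{good} if it is
unlisted and has density at least $2\gamma$. Put into $H$ all edges of $G$ that
do not lie in a good pair. Each such edge touches $V_0$, lies inside a part, lies
in a listed pair, or lies in a pair of density below $2\gamma$. There are at most
$\gamma n^2$ edges of each kind. Also put into $H$ the edges given by
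Fact~\ref{fact:bss} for $G$ and $\xi=\gamma^3/(4M^2)$. For large $n$ there are at
most $\gamma n^2$ of these, so $H$ has at most $\eta n^2$ edges.

Let $(V_i,V_j)$ be good, and let $P\subseteq V_i$ and $P'\subseteq V_j$ have size
at least $\gamma s$. We claim that $H$ has an edge between $P$ and $P'$. By
regularity, $e(P,P')\ge\gamma^3s^2\ge\xi n^2$ in $G$. In any weighted graph,
\[
 2e(P,P')=\cut(P)+\cut(P')-\cut(P\cup P').
\]
Each cut of $G$ has at most $n^2/4$ edges. So the weight between $P$ and $P'$ in
the subgraph of Fact~\ref{fact:bss} is at least $\xi n^2-\frac38\xi n^2>0$, which
proves the claim.

Now fix an order and sets $S,T$ such that $H$ has no arc from $S$ to $T$. For
$i\ge1$, let $S_i$ consist of the $\lceil\gamma s\rceil$ smallest vertices of
$S\cap V_i$, or of all of them if there are fewer. Let $T_i$ consist in the same
way of the largest vertices of $T\cap V_i$.

Let $(u,v)$ be an arc of $G$ from $S$ to $T$. It is not in $H$, so $u\in V_i$ and
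$v\in V_j$ for a good pair. Suppose that $u\notin S_i$ and $v\notin T_j$. Then
$S_i$ and $T_j$ both have at least $\gamma s$ vertices, all of $S_i$ is smaller
than $u$, and all of $T_j$ is larger than $v$. By the claim, $H$ has an edge
between $S_i$ and $T_j$. This edge is an arc from $S$ to $T$, a contradiction.

So every arc of $G$ from $S$ to $T$ has its tail in some $S_i$ or its head in some
$T_j$. At most $2k\lceil\gamma s\rceil\le2\gamma n+2M\le\eta n$ such arcs are
independent.
\end{proof}

\subsubsection{Merging Few Chains}

The next lemma sharpens the predecessor search of \cite{GJ} and its priced
version in \cite{JWZZ}. Paying equally into several accounts is a standard device
for priced queries \cite{CFGKRS,CL}.

\begin{lemma}[Merging]\label{lem:merge}
Suppose that all pairs of cost $0$ have been compared, that $\OPT>0$, and that
$V$ is partitioned into $w$ chains. Then a deterministic polynomial-time
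algorithm sorts $V$ at additional cost at most $8w\log(2n/w)\cdot\OPT$.
\end{lemma}

\begin{proof}
Let $\Lambda=w\log(2n/w)$. The \emph{thresholds} are the numbers $2^jc_{\min}$
for integers $j\ge0$. To \emph{search} a key $v$ at threshold $\tau$, take each of
the $w$ chains in turn, and locate $v$ by binary search among the keys $u\ne v$ of
that chain with $c(u,v)\le\tau$. A chain of length $\ell$ needs at most
$1+\log\ell$ comparisons. By concavity, the search costs at most $\Lambda\tau$.
Afterwards, the order of every pair $\{u,v\}$ with $c(u,v)\le\tau$ is known.

Each key has a \emph{balance}, initially $0$. We search a key whenever its
balance reaches a threshold. We also maintain a set $X$, initially empty, that is
an initial segment of the true order. A \emph{source} is a key outside $X$ such
that no key outside $X$ is known to be smaller. The true minimum of
$V\setminus X$ is always a source, and we call every other source \emph{false}.

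If there is exactly one source, we append it to $X$. Otherwise we pick two
sources and raise both balances by the same amount, until one of them reaches its
next threshold. We then perform the searches that are due, and repeat.

Let $v$ be a false source, and let $u$ be its predecessor in the true order. Then
$u\notin X$, so $u\prec v$ is not yet known. Hence $c(u,v)$ is positive and
exceeds every threshold that the balance of $v$ has reached. The next threshold of
$v$ is therefore at most $2c(u,v)$. It follows that $v$ receives at most
$2c(u,v)$ in total while it is a false source. Summing over $v$, false sources
receive at most $2\OPT$.

At least one of the two sources in each raise is false. So the sum of all
balances never exceeds $4\OPT$. The thresholds grow geometrically, so the
searches of a key cost at most $2\Lambda$ times its final balance. The total cost
is at most $8\Lambda\cdot\OPT$. Each raise takes some key to a new threshold, so
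there are at most $n(1+\log(4\OPT/c_{\min}))$ raises, which is polynomial in the
input size.
\end{proof}

\subsection{Analysis of Algorithm~\ref{alg:main}}

We assume that $n\ge1/\delta$, and that $n$ is large enough for
Lemma~\ref{lem:sparse} with $\eta=\delta^2$.

\begin{lemma}\label{lem:fewchains}
In a round of Algorithm~\ref{alg:main} with $K\ge\OPT$, we have $w\le3\delta n$.
\end{lemma}

\begin{proof}
Form the bipartite graph with a left and a right copy of each key, and with an
edge from the left copy of $u$ to the right copy of $v$ for each arc $(u,v)$ of
$H$. The arcs form an acyclic graph. So partitions of $V$ into $w'$ directed paths
correspond to matchings of size $n-w'$. A maximum matching thus has size $n-w$,
which also shows that the partition can be computed in polynomial time.

By K\H{o}nig's theorem the bipartite graph has a vertex cover of size $n-w$. Let
$S$ be the set of keys whose left copy is outside the cover, and $T$ the set of
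keys whose right copy is outside it. Then $H$ has no arc from $S$ to $T$.

Of the $n-1$ pairs $(x_i,x_{i+1})$, at most $\delta n$ cost more than
$K/(\delta n)$, since their total cost is at most $K$. The others are independent
arcs of $G_K$. At most $n-w$ of them meet the cover, so at least $w-1-\delta n$ of
them go from $S$ to $T$. Lemma~\ref{lem:sparse} gives
$w-1-\delta n\le\delta^2n$, and hence $w\le3\delta n$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:upper}}

If the comparisons of cost $0$ determine the order, the algorithm pays nothing.
Otherwise some consecutive pair has positive cost, so $\OPT\ge c_{\min}$. By
Lemma~\ref{lem:fewchains}, the last round has $K<2\OPT$. In the round with guess
$K$, comparing the edges of $H$ costs at most
$\delta^2n^2\cdot K/(\delta n)=\delta nK$. Over all rounds this is at most
$4\delta n\cdot\OPT$.

The function $w\log(2n/w)$ is increasing for $w\le n/2$, and we merge
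$w\le3\delta n\le n/2$ chains. By Lemma~\ref{lem:merge}, merging costs at most
$24\,\delta\log(1/\delta)\,n\cdot\OPT$. The competitive ratio is therefore at most
\[
 28\,\delta\log(1/\delta)\cdot n ,
\]
which is at most $\varepsilon n$ for small enough $\delta$. The number of rounds
is at most $2+\log(\OPT/c_{\min})$, so the running time is polynomial for fixed
$\delta$. This proves Theorem~\ref{thm:upper}. Since $\varepsilon$ is arbitrary,
$\rho(n)=o(n)$, and the proof of Theorem~\ref{thm:main} is complete.\qed

\begin{thebibliography}{99}

\bibitem{ADLRY} N. Alon, R. A. Duke, H. Lefmann, V. R\"odl, and R. Yuster. The
algorithmic aspects of the regularity lemma. \emph{J. Algorithms}, 16(1), 1994.

\bibitem{AMS} N. Alon, A. Moitra, and B. Sudakov. Nearly complete graphs
decomposable into large induced matchings and their applications. In
\emph{STOC}, 2012.

\bibitem{AKM} S. Angelov, K. Kunal, and A. McGregor. Sorting and selection with
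random costs. In \emph{LATIN}, 2008.

\bibitem{ABKL} S. Assadi, S. Behnezhad, S. Khanna, and H. Li. On regularity lemma
and barriers in streaming and dynamic matching. In \emph{STOC}, 2023.
arXiv:2207.09354.

\bibitem{BSS} J. Batson, D. A. Spielman, and N. Srivastava. Twice-Ramanujan
sparsifiers. \emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem{BF} S. Behnezhad and S. Ferrante. Generalized sorting via four-cycles.
arXiv:2611.06745, 2026.

\bibitem{Behrend} F. A. Behrend. On sets of integers which contain no three terms
in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32, 1946.

\bibitem{CFGKRS} M. Charikar, R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan,
and A. Sahai. Query strategies for priced information. \emph{J. Comput. Syst.
Sci.}, 64(4), 2002. Preliminary version in \emph{STOC}, 2000.

\bibitem{CL} F. Cicalese and E. S. Laber. On the competitive ratio of evaluating
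priced functions. \emph{J. ACM}, 58(3), 2011.

\bibitem{DM} M. Daliri and L. Mackey. Optimal generalized sorting.
arXiv:2612.06291, 2026.

\bibitem{GJ} M. Goswami and R. Jacob. On instance-optimal algorithms for a
generalization of nuts and bolts and generalized sorting. In \emph{APPROX}, 2024.
arXiv:2211.04601.

\bibitem{GK01} A. Gupta and A. Kumar. Sorting and selection with structured
costs. In \emph{FOCS}, 2001.

\bibitem{GK05} A. Gupta and A. Kumar. Where's the winner? Max-finding and sorting
with metric costs. In \emph{APPROX}, 2005.

\bibitem{HKK} Z. Huang, S. Kannan, and S. Khanna. Algorithms for the generalized
sorting problem. In \emph{FOCS}, 2011.

\bibitem{JWZZ} S. H.-C. Jiang, W. Wang, Y. Zhang, and Y. Zhang. Algorithms for
the generalized poset sorting problem. arXiv:2304.01623, 2023.

\bibitem{Karaganis} J. J. Karaganis. On the cube of a graph. \emph{Canad. Math.
Bull.}, 11, 1968.

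\bibitem{KPS} Khanna, Putterman, and Song, 2026. Cited as reported in \cite{DM}.

\bibitem{KN} W. Kuszmaul and S. Narayanan. Stochastic and worst-case generalized
sorting revisited. In \emph{FOCS}, 2021. arXiv:2111.07222.

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi. Triple systems with no six points
carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, Colloq.
Math. Soc. J\'anos Bolyai 18, 1978.

\bibitem{Sekanina} M. Sekanina. On an ordering of the set of vertices of a
connected graph. \emph{Publ. Fac. Sci. Univ. Brno}, 412, 1960.

\bibitem{Szemeredi} E. Szemer\'edi. Regular partitions of graphs. In
\emph{Probl\`emes combinatoires et th\'eorie des graphes (Orsay, 1976)}, CNRS,
1978.

\end{thebibliography}

\end{document}
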